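\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[subsection]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{MainT}{Theorem \ref{main}}
\newtheorem*{MainC}{Corollary \ref{invol}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\renewcommand\labelenumi{(\roman{enumi})}

\begin{document}

\title{Time-Symmetry, Finite Order Automata and Block Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
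\maketitle

\begin{abstract}
A reversible cellular automaton has a block representation if it is a composition of block permutations and partial shifts. Arrighi and Nesme asked whether every time-symmetric automaton, and in particular every involution, has one. We show that the answer is negative in dimension three, the lowest dimension possible. More generally, for every $k\ge2$ we construct a three-dimensional reversible cellular automaton of order $k$ such that none of its nontrivial powers has a block representation, even after idle tracks are added. The automaton adds a constant to the spins of a system whose domain walls carry decorations, and these decorations are counted by traces in a cyclic algebra over $\Q$. As applications, we show that the theorem of Arrighi and Nesme on squares of locally time-symmetric automata is sharp, and that automorphisms of finite order of a full shift need not be products of gate lattices.
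\footnote{2020 {\em Mathematics Subject Classification:} Primary 37B15; Secondary 37B51, 68Q80, 16K20.\\
{\em Keywords:} reversible cellular automata, time-symmetry, block permutations, cyclic algebras.}
\end{abstract}

\tableofcontents

\section{Introduction}

Arrighi and Nesme \cite{AN} found a close link between the time-symmetry of a reversible cellular automaton and the possibility of building it from finite reversible gates. By a classical theorem of Kari \cite{K96}, every reversible cellular automaton in dimension one or two is a composition of block permutations and partial shifts. The corresponding problem in higher dimensions is recorded as open in \cite{AN,Epp}. In any dimension one can \emph{simulate} an automaton by block permutations of a larger alphabet \cite{DL,K99}, but this does not decompose the automaton itself. The exact results of \cite{AN} are that $G\times G^{-1}$ always decomposes, and that $G^2$ decomposes when $G$ is locally time-symmetric. The authors ask whether every time-symmetric automaton, in the sense of \cite{MG}, decomposes. Such an automaton is a product of two involutions, so the question is equivalent to its special case for involutions, which they also raise.

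Our purpose is to answer this question. Automata of finite order are the ones for which a decomposition is most to be expected. An automaton that returns every configuration to its place after $k$ steps has no net flow of information, and in dimension one this flow is the only obstruction to being a product of block permutations \cite{K96}. Nevertheless, we prove the following.

\begin{MainT}
For every $k\ge2$ there is a reversible cellular automaton $F$ on $\Z^3$ such that $F^k=\id$ and none of $F,F^2,\dots,F^{k-1}$ has a stable block representation.
\end{MainT}

The word ``stable'' means that we may first group cells and add tracks on which the automaton acts as the identity; see Definition~\ref{blockdef}. Two difficulties have to be overcome.

The first is that $F^k$ must be exactly the identity, and not merely a product of block permutations. We therefore begin with a shift of finite type on which a symmetry of order $k$ is evident. Its points consist of spins in $\Z/k\Z$ together with a decoration, and the allowed decorations depend only on differences of spins. The symmetry adds $1$ to all spins. We choose the numbers of decorations so that a single spin can always be changed by a local bijection (Corollary~\ref{star}). It follows that, after grouping cells, the system is conjugate to a full shift.

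The second is to find an obstruction. A block representation could be cut along a plane, and this would show that the decorations of a flat domain wall can be recoded as independent symbols. However, the decorations of a disc in the wall are counted by a trace in a cyclic algebra. We show that a recoding would produce a matrix of rank one in that algebra, and a norm computation rules this out.

The case $k=2$ settles the question from \cite{AN}.

\begin{MainC}
There is an involutive, and hence locally time-symmetric, cellular automaton on $\Z^3$ which has no block representation.
\end{MainC}

In particular, Kari's theorem does not extend to dimension three, even for involutions. We make no claim about dimensions four and higher.

Several of our tools come from other settings. Decorating domain walls is an idea from the theory of symmetry-protected phases \cite{CLV}. Our weights are modelled on the state sums of Dijkgraaf and Witten \cite{DW} and of Fukuma, Hosono and Kawai \cite{FHK}. Turning algebraic data into positive integers by means of a dominant real embedding is in the spirit of Lind \cite{Lind}. Cutting an automaton along a hyperplane goes back to \cite{K96}, and is standard for quantum cellular automata \cite{FH}. Three-dimensional quantum automata which are not circuits are studied in \cite{HFH,Yang}, and Azumaya algebras enter the theory of quantum automata over rings in \cite{JY}. Our proofs do not use these quantum results.

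Section~2 introduces circuits and shows how to cut them. In Section~3 we define the decorations and count them. Section~4 contains the construction of the automaton and the proof of the main theorem, and Section~5 the applications.

Throughout, $k\ge2$ is fixed and $\Z_k=\Z/k\Z$. For $n\in\Z_k$ we write $\langle n\rangle$ for its representative in $\{0,\dots,k-1\}$. Distances in $\Z^d$ are measured in the maximum norm, and the \emph{height} of $v\in\Z^3$ is $v_3$. A \emph{product system} on $\Z^d$ is a set $\prod_{v\in\Z^d}A_v$, where each $A_v$ is finite and nonempty. A map between subsets of product systems has \emph{range} $r$ if its value at each site depends only on the input within distance $r$ of that site. A \emph{local isomorphism} is a bijection which, together with its inverse, has finite range. It need not commute with translations. A \emph{reversible cellular automaton} is a local isomorphism of a full shift $A^{\Z^d}$ onto itself which commutes with all translations.

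\section{Block Representations and Circuits}

\subsection{Block representations}

A \emph{block permutation} of $A^{\Z^d}$ divides $\Z^d$ periodically into translates of a box $B$, and applies one permutation of $A^B$ in each of them. A \emph{partial shift} identifies $A$ with a product of finite sets and translates each of the resulting tracks by its own vector.

\begin{Definition}\label{blockdef}
A reversible cellular automaton $G$ has a \emph{block representation} if it is a finite composition of block permutations and partial shifts. It has a \emph{stable block representation} if, for some full shift $C^{\Z^d}$, the automaton $G\times\id_{C^{\Z^d}}$ has a block representation, possibly after grouping cells into boxes.
\end{Definition}

It is convenient to work with a larger class of maps, in which alphabets may change from one step to the next.

\begin{Definition}
A map $\prod A_v\to\prod A'_v$ is \emph{elementary} if it has the following form. There are $r\ge1$, finite nonempty sets $B_{v,w}$ which are singletons when $\|v-w\|>r$, and bijections
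\[A_v\to\prod_wB_{v,w},\qquad \prod_vB_{v,w}\to A'_w.\]
The map splits the symbol at each $v$ by the first bijection, sends the part in $B_{v,w}$ to $w$, and merges the parts arriving at $w$ by the second bijection. A \emph{circuit} is a finite composition of elementary maps.
\end{Definition}

\begin{Remark}\label{circ}
Partial shifts are elementary. So is the map which gathers the contents of each box of a partition at one of its corners, leaving one-letter alphabets elsewhere, and so is its inverse. Hence block permutations are circuits, and grouping cells does not affect whether a map is a circuit. In particular, if $G$ has a stable block representation, then some $G\times\id$ is a circuit.
\end{Remark}

\subsection{Cutting a circuit}

The only property of circuits that we need is the following.

\begin{Lemma}\label{cut}
Let $G$ be a circuit defined on a product system $P$ on $\Z^3$. There are $n\ge1$ and a local isomorphism $H$ from $P$ onto a product system such that, for all $x\in P$,
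\[H(x)_v=x_v\ \text{ if } v_3\le-n,\qquad H(x)_v=G(x)_v\ \text{ if } v_3\ge n.\]
\end{Lemma}

\begin{proof}
We use induction on the number of elementary factors. For the identity take $H=\id$. Let $G=E\circ G'$, where $E$ is elementary with constant $r$, and let $H'$ and $n'$ be given for $G'$.

Starting from $H'(x)$, split and send, as $E$ does, only the symbols at heights at least $n'+r$. These symbols are those of $G'(x)$. A site of height at least $n'+2r$ then receives all its parts, and we merge them. Every other site keeps the tuple of the parts it has received, together with its own symbol if that was not split. This operation is a local isomorphism between product systems, and it changes nothing below height $n'$. Its composition with $H'$ is the required $H$, with $n=n'+2r$.
\end{proof}

\section{Cyclic Algebras, Triangulations and Decorations}

In this section we fix the arithmetic data, use them to define decorations, and prove the counting formula on which both halves of the argument rest.

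\subsection{Cyclic fields and cyclic algebras}

Fix a cyclic extension $K\subset\R$ of $\Q$ of degree $k$, and a prime number $a$ which remains prime in $K$. Such a pair exists. By Dirichlet's theorem there are a prime $\ell\equiv1\pmod{2k}$ and a prime $a$ which is a primitive root modulo $\ell$. Then $a$ remains prime in the $\ell$-th cyclotomic field \cite[Theorem~2.13]{Wash}, and the subfield of degree $k$ is real.

Let $\sigma$ generate the Galois group, let $\Tr$ and $N$ be the trace and norm from $K$ to $\Q$, and let $\alpha=a^{1/k}>0$. Since $a$ remains prime, the exponent of $a$ in $N(x)$ is divisible by $k$ for every nonzero $x\in K$. We shall also use that $x\mapsto(\sigma^p(x))_{p\in\Z_k}$ maps $K$ onto a dense subset of $\R^k$.

\begin{Lemma}\label{basis}
There is a basis $b_1,\dots,b_k$ of $K$ over $\Q$ such that all $b_i$, and all members $b_i^*$ of the dual basis for the trace form, are positive real numbers. Moreover,
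\begin{equation}\label{orth}
\sum_{i=1}^k\sigma^p(b_i)\,\sigma^q(b_i^*)=\delta_{pq}\qquad(p,q\in\Z_k).
\end{equation}
\end{Lemma}

\begin{proof}
For any basis, the matrices $S=(\sigma^p(b_i))_{p,i}$ and $S^*=(\sigma^p(b_i^*))_{p,i}$ satisfy $S^TS^*=I$. Hence $S^*S^T=I$, which is \eqref{orth}. We need the row $p=0$ to be positive in both $S$ and $(S^T)^{-1}$. This is an open condition on an invertible real matrix, and it holds for an orthogonal matrix whose row $0$ is positive. By density it holds for some basis of $K$.
\end{proof}

We fix such a basis. The next definition gives a matrix model of a cyclic algebra.

\begin{Definition}
For $0<j<k$, let $\A_j$ be the set of real matrices $(M_{pq})_{p,q\in\Z_k}$ of the form
\[M_{pq}=\alpha^{\langle j(p-q)\rangle}x_{pq},\qquad x_{pq}\in K,\qquad x_{p+1,q+1}=\sigma(x_{pq}).\]
\end{Definition}

\begin{Lemma}\label{norank}
The set $\A_j$ is a $\Q$-algebra, and it contains no matrix of rank one.
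\end{Lemma}

\begin{proof}
The set is a vector space over $\Q$. It is closed under products because
\[\alpha^{\langle j(p-q)\rangle+\langle j(q-q')\rangle-\langle j(p-q')\rangle}\]
equals $1$ or $a$, and does not change when $1$ is added to $p$, $q$ and $q'$.

Suppose that $M\in\A_j$ has rank one, say $M_{pq}=u_pv_q$. The set of positions of its nonzero entries is a nonempty product set, invariant under $(p,q)\mapsto(p+1,q+1)$. So all entries are nonzero. The identity $\prod_pM_{p+1,p}=\prod_pM_{pp}$ now reads
\[a^jN(x_{10})=N(x_{00}).\]
Comparing exponents of $a$, we find that $k$ divides $j$, a contradiction.
\end{proof}

\subsection{Spins and decorations}

We use the standard triangulation of $\R^3$ with vertex set $\Z^3$. Its tetrahedra have vertices
\[v,\quad v+e_i,\quad v+e_i+e_{i'},\quad v+e_1+e_2+e_3\qquad(v\in\Z^3,\ i\ne i'),\]
so each unit cube is cut into six tetrahedra. The ends of an edge differ by a nonzero vector in $\pm\{0,1\}^3$. We write $\deg\eps$ for the number of tetrahedra containing the edge $\eps$; it is $4$ or $6$.

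Choose, invariantly under translations, an orientation of each triangle and a direction of rotation around each edge. Tetrahedra carry the orientation of $\R^3$, and $[\Delta:t]=\pm1$ is the coefficient of the triangle $t$ in the boundary of the tetrahedron $\Delta$. When we turn around an edge $\eps$ of $\Delta$, we enter $\Delta$ through a triangle $t^-(\Delta,\eps)$ and leave it through a triangle $t^+(\Delta,\eps)$.

A \emph{spin field} is a map $s:\Z^3\to\Z_k$. An edge is \emph{active} if the spins at its ends differ. A \emph{coloring} $c$ assigns a color $c(t,\eps)\in\{1,\dots,k\}$ to each pair formed by a triangle $t$ and an active edge $\eps$ of $t$. We call these the colors of $t$.

Let $t=(u,v,w)$ be a triangle with its chosen orientation, and let $p$ assign an index $p_\eps\in\Z_k$ to each of its active edges. Put
\[m_t(s,p)=\big\langle(s_v-s_u)p_{uv}+(s_w-s_v)p_{vw}+(s_u-s_w)p_{wu}\big\rangle,\]
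where inactive edges contribute zero. This number does not change when a constant is added to all spins, or to all indices. Each edge of a tetrahedron is traversed once in each direction by the faces of its boundary. Therefore
\begin{equation}\label{cocycle}
\sum_{t\subset\Delta}[\Delta:t]\,m_t(s,p)\equiv0\pmod k.
\end{equation}

Given $\kappa\in K$, define the \emph{weight} of $\Delta$ by
\begin{equation}\label{weight}
T_\Delta(s,c)=\sum_p\ \prod_{t\subset\Delta}\alpha^{[\Delta:t]\,m_t(s,p)}\ \prod_{\eps}\sigma^{p_\eps}\Big(b^*_{c(t^-(\Delta,\eps),\eps)}\;\kappa\;b_{c(t^+(\Delta,\eps),\eps)}\Big).
\end{equation}
Here $\eps$ runs over the active edges of $\Delta$, and $p$ runs over all assignments of indices to these edges. If there are no active edges, the weight is $1$.

\begin{Lemma}\label{kappa}
There is $\kappa\in K$ such that all the weights, and the numbers $\Tr(\kappa^4)$ and $\Tr(\kappa^6)$, are positive integers.
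\end{Lemma}

\begin{proof}
By translation invariance, only finitely many numbers are involved. By \eqref{cocycle}, the first product in \eqref{weight} is an integer power of $a$. Thus each term lies in $K$, and $\sigma$ sends the term of $p$ to the term of $p+1$. Hence the weights are rational.

Regard the weights and the two traces as polynomials in the $k$ real variables $\sigma^p(\kappa)$. At the point $(1,0,\dots,0)$ the traces equal $1$. At that point only the term $p=0$ of \eqref{weight} survives, and it is positive by Lemma~\ref{basis}. By density, all the numbers are positive for some $\kappa\in K$. Each of them is either equal to $1$ or homogeneous of positive degree in $\kappa$. Multiplying $\kappa$ by a suitable positive integer therefore clears all denominators.
\end{proof}

We fix such a $\kappa$.

\begin{Definition}
A \emph{decoration} of a spin field $s$ consists of
\begin{enumerate}
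\item a coloring $c$;
\item a label in $\{1,\dots,T_\Delta(s,c)\}$ on each tetrahedron $\Delta$;
\item a label in $\{1,\dots,\Tr(\kappa^{\deg\eps})\}$ on each inactive edge $\eps$.
\end{enumerate}
We write $\Omega_s$ for the set of decorations of $s$, and $\Omega=\{(s,\omega):\omega\in\Omega_s\}$.
\end{Definition}

We store the data of each simplex at its least vertex for the coordinatewise order. This makes $\Omega$ a shift of finite type on $\Z^3$. The weights depend only on differences of spins, so $\Omega_{s+1}=\Omega_s$. Hence
\[R(s,\omega)=(s+1,\omega)\]
is an automorphism of $\Omega$ of order $k$.

\begin{Example}
For $k=2$ one may take $K=\Q(\sqrt2)$, $a=3$, $(b_1,b_2)=(1,\sqrt2)$ and $\kappa=12(7+5\sqrt2)$.
\end{Example}
\noindent{\em Construction:} The dual basis is $(1/2,\sqrt2/4)$. The first product in \eqref{weight} is a power of $3$ between $1/9$ and $9$, and it equals $1$ for $p=0$. Put $\eta=|\sigma(\kappa)|/\kappa<0.006$. The terms with $p\ne0$ have total absolute value at most $9((1+\eta)^6-1)<1$ times the term $p=0$, so the weights are positive. Each edge factor lies in $3\Z[\sqrt2]$, and a tetrahedron with an active edge has at least three of them. So the weights are integers. The two traces are clearly positive integers. \qed

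\subsection{Counting decorations}

Let $B$ be a finite set of tetrahedra. A triangle or edge of $B$ is \emph{inner} if every tetrahedron containing it belongs to $B$, and \emph{outer} otherwise. The edges of an outer triangle are outer. For an outer triangle $t$, put $[B:t]=[\Delta:t]$, where $\Delta$ is the member of $B$ containing $t$.

Fix a spin field $s$. Suppose that, for each active edge $\eps$ of $B$, the members of $B$ containing $\eps$ are consecutive around $\eps$. Let $n_\eps$ be their number. If $\eps$ is outer, we enter this run of tetrahedra through an outer triangle $t^-_\eps$ and leave it through an outer triangle $t^+_\eps$.

\begin{Proposition}\label{count}
Fix the colors of the outer triangles of $B$. The number of ways to color the inner triangles, and to label the tetrahedra and the inactive inner edges of $B$, is
\[\prod_{\eps\text{ inner}}\Tr(\kappa^{\deg\eps})\ \sum_p\ \prod_{t\text{ outer}}\alpha^{[B:t]\,m_t(s,p)}\prod_{\substack{\eps\text{ outer}\\ \text{and active}}}\sigma^{p_\eps}\Big(b^*_{c(t^-_\eps,\eps)}\,\kappa^{n_\eps}\,b_{c(t^+_\eps,\eps)}\Big),\]
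where $p$ runs over the assignments of indices to the active outer edges.
\end{Proposition}

\begin{proof}
Each inactive inner edge contributes the factor $\Tr(\kappa^{\deg\eps})$. It remains to sum $\prod_{\Delta\in B}T_\Delta(s,c)$ over the colors of the inner triangles. Expand each weight by \eqref{weight}, using a separate assignment $p^\Delta$ for each $\Delta$.

Let $\eps$ be an active edge of an inner triangle $t$, and write $t=t^+(\Delta,\eps)=t^-(\Delta',\eps)$. The color $i=c(t,\eps)$ occurs only in the factors $\sigma^{p^\Delta_\eps}(b_i)$ and $\sigma^{p^{\Delta'}_\eps}(b_i^*)$. By \eqref{orth}, summing over $i$ removes these factors and forces $p^\Delta_\eps=p^{\Delta'}_\eps$. The members of $B$ around $\eps$ are consecutive, so each active edge is left with a single index $p_\eps$.

The two powers of $\alpha$ attached to an inner triangle now cancel, since the triangle has opposite signs in its two tetrahedra. The index of an active inner edge then occurs only in $\sigma^{p_\eps}(\kappa^{\deg\eps})$, and summing over it gives $\Tr(\kappa^{\deg\eps})$. The factors that remain are those in the statement.
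\end{proof}

The \emph{star} of a vertex $v$ is the set of tetrahedra containing $v$. Its inner triangles and edges are exactly those containing $v$. Each of its outer edges lies in two consecutive tetrahedra of the star. So Proposition~\ref{count} applies, and the formula does not involve $s_v$. This proves the following.

\begin{Corollary}\label{star}
Fix the spins at the neighbors of $v$ and the colors of the outer triangles of its star. Then the number of ways to decorate the simplices containing $v$ does not depend on the spin at $v$.
\end{Corollary}

\section{Finite Order Automata, Walls and Traces}

\subsection{Construction of the automaton}

Our first task is to identify $\Omega$ with a full shift. We do so by moving the spins, one at a time, to a prescribed field. An element of $\Z_k$ will also denote the corresponding constant spin field. For pairs consisting of a spin field and some other data, let $\rho$ be the map which adds $1$ to all spins and leaves the other data unchanged.

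\begin{Proposition}\label{phi}
For each spin field $g$ there is a local isomorphism
\[\Phi_g:\Omega\to\Z_k^{\Z^3}\times\Omega_g,\]
and these maps have the following properties.
\begin{enumerate}
\item There is a constant $r_0$ such that $\Phi_g(s,\omega)_v$ depends only on $g$, $s$ and $\omega$ within distance $r_0$ of $v$.
\item $\Phi_0$ commutes with the translations in $2\Z^3$.
\item $\Phi_0\circ R^j=\rho^j\circ\Phi_{-j}$ for all $j$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $s$ and $s'$ differ at most at $v$. For each coloring of the outer triangles of the star of $v$, Corollary~\ref{star} gives a bijection between the ways to decorate the simplices containing $v$ for $s$ and for $s'$. These two sets depend only on that coloring and on the differences of spins in the star. We choose the bijections to depend only on the same data, and to be invariant under translations.

A tetrahedron which does not contain $v$ keeps its spins and colors, and hence its weight. So we obtain a bijection $\Omega_s\to\Omega_{s'}$, which we call the \emph{move} at $v$. It reads only the star of $v$, and it changes only simplices containing $v$.

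Two distinct vertices in the same coset of $2\Z^3$ are not adjacent. The moves at the vertices of one coset therefore do not interfere, and can be made simultaneously. Fix an order of the eight cosets. Given $(s,\omega)$, store a copy of $s$. Then go through the cosets in order, changing the spin at each $v$ to $g_v$ by the move at $v$. This ends with a decoration $\omega'\in\Omega_g$, and we put $\Phi_g(s,\omega)=(s,\omega')$.

Each of the eight steps has finite range. Each can be undone with finite range, because the stored copy of $s$ tells us which moves were made. This shows that $\Phi_g$ is a local isomorphism and proves (i). Property (ii) is clear. For (iii), the moves leading from $s+j$ to $0$ are the same as those leading from $s$ to $-j$, since they depend only on differences of spins.
\end{proof}

A constant field has no active edges. Its decorations are thus arbitrary labellings of the edges, and $\Z_k^{\Z^3}\times\Omega_0$ is a full shift $A^{\Z^3}$.

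\begin{Definition}\label{defF}
We define $F=\Phi_0\circ R\circ\Phi_0^{-1}:A^{\Z^3}\to A^{\Z^3}$.
\end{Definition}

The map $F$ is a local isomorphism of order $k$ which commutes with $2\Z^3$. Once cells are grouped into $2\times2\times2$ boxes, it is a reversible cellular automaton with alphabet $A^8$.

\subsection{Walls and block representations}

Fix $0<j<k$. Let $g$ be the spin field equal to $0$ at heights at most $0$, and to $-j$ at heights at least $1$. Its active edges are those which cross the plane of height $1/2$. Thus $\Omega_g$ is the product of two sets. One is the product system of labels on inactive edges. The other is the set $W_j$ of colors and tetrahedron labels in the layer $\R^2\times[0,1]$. We call $W_j$ the \emph{wall}.

We regard $W_j$ as a set of tilings of the plane by unit squares, indexed by $\Z^2$. A tile records the labels of the six tetrahedra of a unit cube and the colors of all their triangles. Adjacent tiles must agree on the two triangles of their common side. Passing to this description is a local isomorphism. Since all weights are positive, every coloring occurs in some tiling.

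The plane of height $1/2$ meets each active edge in a point. A triangle with an active edge has exactly two, and it meets the plane in the segment joining the two corresponding points. So, if a finite set $\Lambda$ of squares forms a closed disc, its boundary curve passes through a cyclic sequence of triangles. We call them the \emph{boundary triangles} of $\Lambda$.

\begin{Lemma}\label{trace}
Suppose that $\Lambda$ forms a closed disc. Its boundary triangles can be listed in cyclic order as $t_1,\dots,t_h$ so that the number of tilings of $\Lambda$ with prescribed colors on these triangles is
\[\tr(M_1M_2\cdots M_h).\]
Here $M_i\in\A_j$ depends only on $\Lambda$, on $i$ and on the colors of $t_i$. As these colors vary, the matrices $M_i$ span the space of all real $k\times k$ matrices.
\end{Lemma}

\begin{proof}
Let $B$ be the set of tetrahedra of the layer which lie over $\Lambda$. Since $\Lambda$ is a disc, Proposition~\ref{count} applies. The active outer edges are the points of the boundary curve between consecutive boundary triangles. The remaining outer triangles are horizontal and have $m_t=0$. No inactive edge is inner.

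Orient the boundary triangles as faces of $B$. Each of them runs down one of its active edges and up the other. Consecutive ones run along their common edge in opposite directions. We may therefore number them so that $t_i$ runs down $\eps_i$ and up $\eps_{i+1}$, with indices modulo $h$. Writing $p=p_{\eps_i}$ and $q=p_{\eps_{i+1}}$, we obtain
\[[B:t_i]\,m_{t_i}\equiv j(p-q)\pmod k,\]
and the integer on the left depends only on $p-q$.

Put
\[(M_i)_{pq}=\alpha^{[B:t_i]\,m_{t_i}}\ \sigma^p(\kappa^{n_{\eps_i}}y)\ \sigma^q(y'),\]
where $y$ and $y'$ are the members of the basis, or of the dual basis, which the two colors of $t_i$ contribute to the formula of Proposition~\ref{count}. The power of $\alpha$ here is $\alpha^{\langle j(p-q)\rangle}$ times a rational number depending only on $p-q$. Hence $M_i\in\A_j$. The sum over $p$ in Proposition~\ref{count} is $\tr(M_1\cdots M_h)$, and we absorb the positive integer in front of it into $M_1$.

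As the colors vary, the vectors $(\sigma^p(y))_p$ run through a basis of $\R^k$, and independently so do the vectors $(\sigma^q(y'))_q$. Their outer products span all matrices. Multiplying each entry by a fixed nonzero number preserves this property.
\end{proof}

We can now show that the wall cannot be recoded as a family of independent symbols.

\begin{Proposition}\label{wall}
There are no product systems $P_1,P_2$ on $\Z^2$ such that $W_j\times P_1$ is locally isomorphic to $P_2$.
\end{Proposition}

\begin{proof}
Suppose that $\Theta:W_j\times P_1\to P_2$ and its inverse both have range $r\ge1$. Put $L=10r$ and consider the following subsets of $\Z^2$:
\[\Lambda=[-L,L]^2,\qquad I=\{v:|v_1|\le r,\ |v_2|\ge L-r\},\]
\[D^{\pm}=\{v\in\Lambda:|v_1|\le2r,\ \pm v_2\ge L-2r\}.\]
The set $\Lambda'=\Lambda\setminus(D^+\cup D^-)$ is a square with two notches, so it forms a closed disc.

Choose a triangle $t$ in the left side of the tile at $(-L,0)$, and a triangle $t'$ in the right side of the tile at $(L,0)$. For pairs of colors $\beta$ and $\gamma$, let $w^{\beta\gamma}\in W_j$ have colors $\beta$ on $t$ and $\gamma$ on $t'$, with all other colors and all labels equal to $1$. Write $o=(1,1)$, fix $y^0\in P_1$, and put $z^0=\Theta(w^{oo},y^0)$. Define
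\[S_{\beta\gamma}=\big\{x\in W_j\times P_1:\ x=(w^{\beta\gamma},y^0)\text{ outside }\Lambda,\ \ \Theta(x)=z^0\text{ on }I\big\}.\]
These sets are finite, and $S_{oo}$ is not empty. We compute the rank of the matrix $(|S_{\beta\gamma}|)_{\beta,\gamma}$ in two ways.

We first count in $W_j\times P_1$. A site within distance $r$ of the upper half of $I$ either lies in $D^+$, or lies outside $\Lambda$ and has a prescribed symbol which does not depend on $\beta$ or $\gamma$. The same holds for the lower half of $I$ and $D^-$. Hence an element of $S_{\beta\gamma}$ is obtained as follows. We choose a pattern on $D^+$ from a certain set and, independently, a pattern on $D^-$ from a certain set. Neither set depends on $\beta$ or $\gamma$. We then choose arbitrary symbols of $P_1$ on $\Lambda'$, and a tiling of $\Lambda'$ with the resulting boundary colors.

The boundary of $\Lambda'$ passes through $t$, one notch, $t'$ and the other notch, in this cyclic order. Apply Lemma~\ref{trace} to $\Lambda'$ and sum over the two patterns. Since $\A_j$ is a $\Q$-algebra, we get
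\[|S_{\beta\gamma}|=\tr(M_\beta\,X\,M'_\gamma\,Y)\]
for fixed $X,Y\in\A_j$. Here the matrices $M_\beta$ span all real $k\times k$ matrices, and so do the $M'_\gamma$. The rank of $(|S_{\beta\gamma}|)$ is therefore the rank of the linear map $M'\mapsto XM'Y$, which is $\rank X\cdot\rank Y$.

Next we count in $P_2$. The set $\Theta(S_{\beta\gamma})$ consists of the $z\in P_2$ which equal $z^0$ on $I$ and satisfy
\begin{equation}\label{cond}
\Theta^{-1}(z)_v=(w^{\beta\gamma},y^0)_v
\end{equation}
for every $v\notin\Lambda$. Divide the complement of $I$ into a left part, where the first coordinate is negative, and a right part, where it is not.

Let $v\notin\Lambda$ with $v_1\le0$. Suppose that $u$ is within distance $r$ of $v$ and $u_1\ge0$. Then $|v_1|\le r$, so $|v_2|>L$, and thus $u\in I$. Hence condition \eqref{cond} at $v$ involves only $I$ and the left part. It also does not depend on $\gamma$. In the same way, if $v_1>0$, the condition involves only $I$ and the right part, and does not depend on $\beta$.

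As $P_2$ is a product system, $\Theta(S_{\beta\gamma})$ is in bijection with a product $U_\beta\times V_\gamma$, where $U_\beta$ is a set of patterns on the left part and $V_\gamma$ is a set of patterns on the right part. The sets $U_o$ and $V_o$ are nonempty and all these products are finite, so all $U_\beta$ and $V_\gamma$ are finite. Thus $|S_{\beta\gamma}|=|U_\beta|\,|V_\gamma|$, and our matrix has rank one.

It follows that $\rank X=1$, which contradicts Lemma~\ref{norank}.
\end{proof}

We are ready for the main result.

\begin{Theorem}\label{main}
For every $k\ge2$ there is a reversible cellular automaton $F$ on $\Z^3$ such that $F^k=\id$ and none of $F,F^2,\dots,F^{k-1}$ has a stable block representation.
\end{Theorem}

\begin{proof}
Take $F$ from Definition~\ref{defF}, and let $0<j<k$. By Remark~\ref{circ}, it is enough to show that $G=F^j\times\id$ is not a circuit on $A^{\Z^3}\times C^{\Z^3}$, for any alphabet $C$. Suppose that it is, and let $H$ and $n$ be given by Lemma~\ref{cut}.

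Let $g$ be the spin field which defines the wall $W_j$, and consider the local isomorphism
\[\Psi=(\Phi_g\circ\Phi_0^{-1})\times\id:\ A^{\Z^3}\times C^{\Z^3}\to\Z_k^{\Z^3}\times\Omega_g\times C^{\Z^3}.\]
By Proposition~\ref{phi}(iii), we have $\Phi_{-j}\circ\Phi_0^{-1}=\rho^{-j}\circ F^j$. After increasing $n$, Proposition~\ref{phi}(i) therefore gives
\[\Psi(x)_v=x_v\ \text{ if }v_3\le-n,\qquad\Psi(x)_v=(\rho^{-j}G(x))_v\ \text{ if }v_3\ge n.\]
Fix a configuration $x^0$ and put
\[E=\{x:\ x_v=x^0_v\text{ if }v_3\le-n,\quad G(x)_v=G(x^0)_v\text{ if }v_3\ge n\}.\]
A configuration $x$ belongs to $E$ if, and only if, $H(x)$ and $H(x^0)$ agree outside the slab $|v_3|<n$. Since $\rho$ permutes the symbols at each site, the same statement holds with $\Psi$ in place of $H$.

Now regard each vertical column of the slab as one site of $\Z^2$. Then $H(E)$ is a product system $P_2$ on $\Z^2$. Likewise $\Psi(E)=W_j\times P_1$, where the product system $P_1$ holds the spins, the labels of inactive edges and the symbols from $C$ in the slab. The map $H\circ\Psi^{-1}$ restricts to a local isomorphism from $W_j\times P_1$ onto $P_2$. This contradicts Proposition~\ref{wall}.
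\end{proof}

\section{Applications}

\subsection{Gate lattices and conjugacy}

A \emph{gate} on a full shift permutes the patterns in a finite window and changes nothing else. A \emph{gate lattice} applies commuting translates of a gate along a coset of a finite index subgroup \cite{Salo}. On a one-dimensional full shift, every automorphism of finite order is inert, and so is a product of gate lattices; see \cite{Salo}, which builds on Wagoner \cite{Wag}. This fails in dimension three.

\begin{Corollary}
Let $F$ be as in Definition~\ref{defF}, let $0<j<k$, and let $G=F^j\times\id$, where the identity acts on any full shift.
\begin{enumerate}
\item $G$ is not a product of gate lattices.
\item No local isomorphism onto a full shift conjugates $G$ to a block permutation. In particular, none conjugates $G$ to a permutation of symbols.
\end{enumerate}
\end{Corollary}

\begin{proof}
Consider commuting gates, at most one for each site, whose windows lie within a fixed distance of their sites. We can sort them into finitely many families, each with pairwise disjoint windows. Their product is therefore a circuit. The proof of Theorem~\ref{main} shows that $G$ is not a circuit, and (i) follows.

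For (ii), suppose that $\Theta$ and $\Theta^{-1}$ have range $r$, and let $\chi$ be the gate acting on one block. The map $\Theta^{-1}\chi\Theta$ changes only sites within distance $r$ of the block, and the new symbols depend only on sites within distance $2r$ of it. So it is a gate with a window of bounded size. These gates commute, and by continuity their product is the conjugate of the block permutation. Hence that conjugate is a circuit, and it cannot be $G$.
\end{proof}

\subsection{Time-symmetric automata}

A reversible cellular automaton $G$ is \emph{time-symmetric} if $G^{-1}=JGJ$ for some cellular automaton $J$ with $J^2=\id$ \cite{MG}. It is \emph{locally time-symmetric} if $J$ can be taken to be a permutation of symbols \cite{AN}. An involution is locally time-symmetric, with $J=\id$. Taking $k=2$ in Theorem~\ref{main}, we obtain the following.

\begin{Corollary}\label{invol}
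There is an involutive, and hence locally time-symmetric, cellular automaton on $\Z^3$ which has no block representation.
\end{Corollary}

It is proved in \cite[Corollary~2]{AN} that the square of a locally time-symmetric automaton has a block representation. By Corollary~\ref{invol}, the square cannot be replaced by the automaton itself. We end with the question posed in the conclusion of that paper.

\medskip
\noindent{\bf Question:} Does every time-symmetric cellular automaton have an exact block representation?
\medskip

The answer is yes in dimensions one and two, by Kari's theorem \cite{K96}. By Corollary~\ref{invol}, it is no in dimension three.

\end{document}
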